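\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newcommand{\cB}{{\cal B}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cW}{{\cal W}}
\newcommand{\gA}{\mathfrak{A}}
\newcommand{\gE}{\mathfrak{E}}
\newcommand{\gH}{\mathfrak{H}}
\newcommand{\gS}{\mathfrak{S}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\Qlb}{\bar{\mathbb Q}_\ell}
\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\Fqn}{{\mathbb F}_{q^n}}
\newcommand{\Gc}{\check{G}}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Rep}{\on{Rep}}
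\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\GL}{\on{GL}}
\newcommand{\Av}{\on{Av}}
\newcommand{\Fr}{\on{Fr}}
\newcommand{\tr}{\on{tr}}
\newcommand{\Tr}{\on{Tr}}
\newcommand{\Ex}{\on{Ex}}
\newcommand{\sym}{\on{sym}}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\cre}{\on{cr}}
\newcommand{\ann}{\on{ann}}
\newcommand{\rot}{\on{rot}}
\newcommand{\cusp}{{\rm cusp}}
\newcommand{\all}{{\rm all}}
\newcommand{\RG}{\on{R\Gamma}}
\newcommand{\He}{\on{H}}
\newcommand{\K}{\on{K}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}

\newtheorem{Th}{Theorem}
\newtheorem{Lm}{Lemma}
\newtheorem{Pp}{Proposition}
\newtheorem{Cor}{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\theoremstyle{definition}
\newtheorem{Def}{Definition}

\begin{document}

\title{Automorphic forms as traces of automorphic sheaves}
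\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $X$ be a smooth projective curve over $\Fq$, $G$ a split reductive group, and $N$ any effective divisor on $X$. We prove that every compactly supported automorphic function of level $N$ is a locally finite linear combination of Frobenius traces of irreducible perverse sheaves on $\Bun_{G,N}$ whose Hecke transforms are lisse along $X-N$. There is no condition on the characteristic. For semisimple $G$, a cusp form with geometrically irreducible parameter is a finite combination of traces of perverse Hecke eigensheaves.

We deduce that V.~Lafforgue's decomposition of the cusp forms by Langlands parameters is defined over $\Qb$. This is the rationality assertion of his conjecture on independence of $\ell$. We also obtain a partial independence of $\ell$.
\end{abstract}

\centerline{\scshape 1. Introduction}

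\medskip\noindent
Let $X$ be a smooth projective geometrically connected curve over $\Fq$, and $G$ a split reductive group. V.~Lafforgue \cite{VL} has decomposed the $\Qlb$-valued cusp forms of level $N$ into subspaces $\gH_\sigma$ indexed by $\Gc$-local systems $\sigma$ on $X-N$. Two things are expected of these subspaces. The first is the premise of the geometric Langlands program: their elements should come, by taking traces of Frobenius, from perverse sheaves on $\Bun_{G,N}$ on which the Hecke functors act through local systems. The second is Conjecture~12.12 of \cite{VL}: the decomposition should be defined over $\Qb$, be independent of $\ell$, and be indexed by motivic parameters.

For $G=\GL_n$ the space $\gH_\sigma$ is an eigenspace of the Hecke operators, so it is defined over $\Qb$. Now take $G=\on{SL}_n$ with $n\ge 3$. Non-isomorphic $\on{PGL}_n$-local systems can have the same Frobenius conjugacy classes (cf.\ \cite{Bl}). The corresponding spaces are then separated by the excursion operators, which are built from the monodromy of $\ell$-adic cohomology and have no evident rationality. This phenomenon is excluded by condition (A) in Lysenko's conjectural construction \cite{Ly} of the sheaf behind a generic unramified cusp form.

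The first expectation is well understood for $N=0$. For $\GL_n$ see \cite{Dr1,La,FGV,Ga1}. For general $G$, under restrictions on the characteristic, the unramified automorphic functions are the categorical trace of Frobenius on the sheaves with lisse Hecke transforms \cite{A1,A2}, and this category is described in \cite{GR,O1}. With ramification, eigensheaves have been constructed in special situations, such as tame unipotent monodromy \cite{He,O2} and rigid automorphic data \cite{HNY}. A conjectural general picture is given in \cite{Ga2}. As for the second expectation, \cite{GLR} puts a $\QQ$-structure on the abstract excursion algebra, without comparing it with the one on functions. The coarser decomposition by Arthur type is shown to be rational in \cite{O3}.

Here we prove the first expectation for every $G$, $N$ and $q$, in the form of Theorems~\ref{Th1} and~\ref{Th2}. We deduce that every $\gH_\sigma$ is defined over $\Qb$ (Theorem~\ref{Th3}). On independence of $\ell$ our result is partial (Theorem~\ref{Th4}), and we do not construct motivic parameters.

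The starting point is the heuristic of (\cite{Ly}, Sect.~2.8): an averaging functor of high degree attached to $\sigma$ should annihilate the whole spectrum except $\sigma$. We make this exact in the Grothendieck group by testing on functions over all the fields $\Fqn$, as was done in \cite{FGV} for the vanishing conjecture. This takes three ingredients. The first is a bound for the ramification of parameters that is uniform in $n$. The second is a criterion for recognizing automorphic sheaves inside a virtual sheaf. The third is a modification of the averaging functors that detects reducible and non-tempered parameters.

The results are stated in Sect.~2. The three ingredients occupy Sect.~3, 4 and 5. In Sect.~6 we compute the excursion operators on traces of automorphic sheaves and prove the rationality. Hecke eigensheaves are constructed in Sect.~7.

\bigskip
\centerline{\scshape 2. Statements}

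\bigskip\noindent
2.1 {\scshape Notation\ } Let $k$ be an algebraic closure of $\Fq$, and $\ell$ a prime not dividing $q$. Fix an embedding $\Qb\subset\Qlb$, a square root of $q$, and an isomorphism $\Qlb\simeq\mathbb C$. Let $G$ be split, connected and reductive, with dual group $\Gc$ over $\Qlb$. Let $N$ be an effective divisor on $X$, and $U=X-N$. Fix $y\in U(k)$. Put $\pi=\pi_1(U_k,y)$ and let $\Gamma\supset\pi$ be the Weil group of $U$.

As in \cite{VL}, fix a lattice $\Xi$ in the id\`ele class group of the center of $G$. It is trivial for semisimple $G$. Put
$$
\cB=\Bun_{G,N}/\Xi,
$$
where $\Bun_{G,N}$ classifies $G$-bundles on $X$ trivialized over $N$. The stack $\cB$ is isomorphic to a finite union of components of $\Bun_{G,N}$. Let $C_c$ be the space of finitely supported $\Qlb$-valued functions on $\cB(\Fq)$. The subspace $C_\cusp\subset C_c$ of cusp forms is finite-dimensional and defined over $\QQ$. For $f\in C_c$ and any function $g$ put $\<f,g\>=\sum_b f(b)g(b)/|\Aut b|$.

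By a complex on a stack $Y$ we mean a $\Qlb$-complex on $Y_k$ that is bounded and constructible on each quasi-compact open. Its \emph{constituents} are the irreducible subquotients of its perverse cohomology sheaves over $k$. Sums of sheaves are allowed to be \emph{locally finite}, meaning that only finitely many terms are nonzero on each quasi-compact open.

A Weil complex $K$ comes with an isomorphism $\Fr^*K\simeq K$. It has trace functions $\tr_n K$ on $Y(\Fqn)$, and we write $\tr K$ for $\tr_1K$. The words pure and mixed are used as in \cite{De,BBD,Su}; in particular the Frobenius eigenvalues are algebraic. A complex over $k$ is called pure if it has a pure Weil structure over some $\Fqn$. Let $\K(Y)$ be the group of locally finite $\ZZ$-combinations of simple pure Weil perverse sheaves.

\bigskip\noindent
2.2 {\scshape Automorphic sheaves\ } For a finite set $I$ and $R\in\Rep(\Gc^I)$ one has the Hecke functor $\He_R$ from complexes on $\cB$ to complexes on $\cB\times U^I$. The factors of $U^I$ are called legs. We normalize so that the trivial representation gives $K\mapsto K\boxtimes\Qlb$. These functors are compatible with composition, with permutation of the legs, and with restriction to diagonals (fusion). Write $\He_{R,y}$ for the functor obtained by placing all legs at $y$.

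If $A$ is pure and perverse, then $\He_R(A)$ and $\He_{R,y}(A)$ are pure. By the decomposition and hard Lefschetz theorems \cite{BBD,Su}, they are direct sums of shifts of irreducible perverse sheaves, and $\pH^i\He_{R,y}(A)\simeq\pH^{-i}\He_{R,y}(A)$.

\begin{Def}
A complex on $Y\times U$ is \emph{of product type} if each of its constituents has the form $B\boxtimes L[1]$, with $L$ a local system on $U_k$. An \emph{automorphic sheaf} is a pure irreducible perverse sheaf $A$ on $\cB_k$ such that $\He_R(A)$ is of product type for every $R\in\Rep(\Gc)$. A \emph{Weil automorphic sheaf} is an automorphic sheaf with a pure Weil structure over $\Fq$.
\end{Def}

For $N=0$ this is the condition called Hecke-lisse in \cite{Ga2}. In good characteristic it then amounts to nilpotent singular support \cite{A1}. As usual, a \emph{Hecke eigensheaf} with eigenvalue $\sigma$ is a complex $F$ with isomorphisms $\He_R(F)\simeq F\boxtimes R_\sigma$ for all $I$ and $R$, natural in $R$ and compatible with fusion and composition. It is a Weil eigensheaf if $F$, $\sigma$ and these isomorphisms carry Weil structures.

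\bigskip\noindent
2.3 {\scshape Excursion operators\ } We use the following results of V.~Lafforgue \cite{VL} and C.~Xue \cite{X1,X2}.

\begin{itemize}
\item[(L1)] Let $\cH^j_R$ be the $j$-th direct image with compact supports on $U^I$ of the Satake sheaf of $R$ on the stack of shtukas (of level $N$, modulo $\Xi$). It is ind-lisse on $U^I_k$. Its monodromy and the partial Frobenius maps define an action of $\Gamma^I$ on its fibre, compatible with fusion. For $I=\emptyset$ and $j=0$ one gets $C_c$.

\item[(L2)] The excursion operators define an action on $C_c$ of the algebra of $\Gc$-invariant functions on the scheme $\Hom(\Gamma,\Gc)$, where $\Gamma$ is taken discrete. Its image $\gE\subset\End(C_c)$ contains the algebra $\TT$ of spherical Hecke operators at the points of $U$, compatibly with the Satake isomorphism. The space $C_c$ is finitely generated over the Hecke algebra at any one point of $U$. So $\gE$ is finitely generated, and finite over $\TT$. Each character of $\gE$ is the evaluation at a continuous semisimple $\sigma:\Gamma\to\Gc$, unique up to conjugation.

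\item[(L3)] The algebra $\gE$ preserves $C_\cusp$ and commutes there with the full Hecke algebra of level $N$. Its generalized eigenspaces in $C_\cusp$ are the $\gH_\sigma$.
\end{itemize}

The same holds over $\Fqn$. Let $\TT_n$ be the corresponding algebra of spherical Hecke operators, and $\Sigma_n$ the set of parameters given by (L2). Write $T(\sigma)$ for the value of $T\in\TT_n$ at $\sigma\in\Sigma_n$. An excursion operator is called \emph{geometric} if it comes from a function on $\Hom(\pi,\Gc)$. A parameter $\sigma$ is \emph{geometrically irreducible} if $\sigma(\pi)$ lies in no proper parabolic subgroup.

\bigskip\noindent
2.4 {\scshape Main results}

\begin{Th}
\label{Th1}
Every $f\in C_c$ is a locally finite sum $\sum_A c_A\tr A$ over Weil automorphic sheaves $A$. If $f$ takes values in $\Qb$, one can take $c_A\in\Qb$.
\end{Th}

The proof is in Section~5.2. For irreducible parameters one gets eigensheaves in the strict sense.

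\begin{Th}
\label{Th2}
Let $G$ be semisimple and $\sigma$ geometrically irreducible. Every $f\in\gH_\sigma$ is a finite linear combination of trace functions of perverse Weil Hecke eigensheaves on $\cB$. The functionals $\<\cdot,\tr F\>$, where $F$ runs through such eigensheaves with eigenvalue $\sigma$, span the dual of $\gH_\sigma$.
\end{Th}

This is proved in Section~7.

\begin{Th}
\label{Th3}
The image of $\gE$ in $\End(C_\cusp)$ is spanned by operators defined over $\Qb$. In particular, every $\gH_\sigma$ is spanned by $\Qb$-valued cusp forms.
\end{Th}

\begin{Th}
\label{Th4}
1) The set of lines $\Qb\cdot\tr A$, for $A$ a Weil automorphic sheaf, depends neither on $\ell$ nor on the embedding $\Qb\subset\Qlb$.

\noindent
2) There is a decomposition $C_\cusp(\Qb)=\oplus_\alpha C_\alpha$ into Hecke submodules, permuted by $\on{Gal}(\Qb/\QQ)$, with the following property. For every $\ell$ and every embedding, the spherical Hecke operators and the geometric excursion operators act on $C_\alpha\otimes\Qlb$ by scalars. If $C_\alpha\otimes\Qlb$ has a nonzero projection to $\gH_\sigma$ and $\sigma(\pi)$ is Zariski dense in $\sigma(\Gamma)$, then $C_\alpha\otimes\Qlb\subset\gH_\sigma$.
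\end{Th}

These two theorems are proved in Sections~6.3 and~6.4.

\begin{Rem}
Theorem~\ref{Th4} is weaker than the independence of $\ell$ conjectured in \cite{VL}. We do not show that two pieces $C_\alpha$ with the same parameter for one $\ell$ have the same parameter for another. The pieces also need not separate parameters that agree on $\pi$ and have the same Frobenius classes.
\end{Rem}

\medskip\noindent
2.5 {\scshape The three ingredients\ } The first is a bound which is already sharp for $\GL_1$.

\begin{Pp}
\label{Pp_slopes}
Let $x$ have multiplicity $m>0$ in $N$. For all $n$, every $\sigma\in\Sigma_n$ is trivial on the upper ramification groups at $x$ of index $>m-1$.
\end{Pp}

Fix a faithful representation $V_0$ of $\Gc$. Put $V=V_0\oplus V_0^*$ and $r=\dim V$. Then $\wedge^rV$ is trivial, and every irreducible representation occurs in a tensor power of $V$. Let $\cW$ be a finite Frobenius-stable set of irreducible local systems on $U_k$. Its members are pure by (\cite{LL}, Theorem~VII.6). Say that $\sigma\in\Sigma_n$ is \emph{of type $\cW$} if all irreducible summands of $V_\sigma|_\pi$ lie in $\cW$.

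\begin{Pp}
\label{Pp_criterion}
Let $F\in\K(\cB)$. Suppose that for every $n$ the function $\tr_nF$ has finite support and is killed by every element of $\TT_n$ that vanishes at all parameters of type $\cW$. Then all constituents of $F$ are automorphic.
\end{Pp}

Let $U'\subset U$ be a nonempty affine open, and $W$ a mixed Weil local system on $U'$. As in \cite{FGV,Ly}, define the averaging functor
$$
\Av^d_W(K)=\Bigl(\on{pr}_!\bigl(W^{\boxtimes d}\otimes\He_{V^{\boxtimes d}}(K)\bigr)\Bigr)^{\gS_d},
\qquad \on{pr}:\cB\times U'^d\to\cB .
$$
We will also use the functor
$$
\Lambda(K)=\bigl(\sym_*\He_{V^{\boxtimes r}}(K)\bigr)^{\sgn},
\qquad \sym:\cB\times U^r\to\cB\times U^{(r)},
$$
where the superscript denotes the summand on which $\gS_r$ acts by the sign. For a local system $L$ put $\Lambda L=(\sym_*L^{\boxtimes r})^\sgn$.

By fusion and the trace formula, these functors act on trace functions by Hecke operators. Namely, $\tr_n\Av^d_W(K)=c_d\tr_nK$ and $\tr_n\Lambda(K)(\cdot,D)=T_D\tr_nK$ for $D\in U^{(r)}(\Fqn)$, where $c_d,T_D\in\TT_n$ satisfy
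\begin{equation}
\label{eq_values}
\sum_d c_d(\sigma)t^d=L(U'\otimes\Fqn,\,W\otimes V_\sigma,\,t),
\qquad T_D(\sigma)=\tr_n(\Lambda V_\sigma)(D).
\end{equation}
For each $n$ we normalize the Satake isomorphism by the square root of $q^n$ for which this holds. The other choice does not change the restrictions $\sigma|_\pi$.

\begin{Pp}
\label{Pp_averaging}
Let $\sigma\in\Sigma_1$, and let $\cW$ be the set of irreducible summands of $V_\sigma|_\pi$. There is a $\ZZ$-linear combination $\Pi$ of composites of averaging functors whose Hecke operators $\Pi_n\in\TT_n$ have the following properties:
\begin{itemize}
\item $\Pi_1(\sigma)\ne0$;
\item $\Pi_n(\sigma')=0$ for all $n$ and all $\sigma'\in\Sigma_n$ not of type $\cW$.
\end{itemize}
\end{Pp}

\bigskip
\centerline{\scshape 3. Ramification of parameters}

\bigskip\noindent
In this section we prove Proposition~\ref{Pp_slopes}. Ramification is measured on a dilatation of the diagonal, following Abbes and Saito \cite{AS}. The idea of moving the legs of a shtuka into the level goes back to \cite{GL}.

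\bigskip\noindent
3.1 \ We may assume $n=1$, and we work over $k$. Let $t$ be a rational function with a simple zero at $x\in X(k)$. Put
$$
D=\Spec k[[z,u]],\qquad D_0=\{u=0\},\qquad D^*=\{z\ne0\},\qquad D_0^*=D_0\cap D^*.
$$
Let $x_1,x_2:D\to X$ be the points that reduce to $x$ and satisfy $t(x_1)=z$, $t(x_2)=z+uz^m$. They map $D^*$ to $U^2$, and $D_0^*$ to the diagonal. For $f\in C_c$, the unit $\Qlb\to V\otimes V^*$ gives a section $\cre(f)$ of $\cH^0_{V\boxtimes V^*}$ over the diagonal.

\begin{Lm}
\label{Lm_extend}
The restriction of $\cre(f)$ to $D_0^*$ extends to a section over $D^*$.
\end{Lm}
\begin{proof}
We extend a chart of the stack of shtukas across $z=0$.

Let $s$ be the coordinate on $\PP^1$. Consider the Beilinson--Drinfeld Grassmannian over $\Spec k[u]$ of $G$-bundles on $\PP^1$ trivialized away from $s=0$ and $s=u$. The locus where the bundle is trivial is open. It consists of the maps $g:\PP^1-\{0,u\}\to G$ with $g(\infty)=1$. Let $\Omega$ be its intersection with the support of the Satake sheaf $\cS$ of $V\boxtimes V^*$, pulled back to $D$. This is a $D$-scheme of finite type.

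The coordinates of $g$ are polynomials in $1/s$ and $1/(s-u)$. Substitute $s=(t-z)/z^m$. They become polynomials in the two functions $z^m/(t-t(x_i))$. So $g$ becomes a $G$-valued function on the complement of $x_1\cup x_2$ in a neighbourhood of $x\cup x_1\cup x_2$ in $X\times\Omega$. Over $D^*$ we can restrict it to the divisor $mx$. Each $t(x_i)$ is $z$ times a unit, and
$$
\frac{z^m}{t-t(x_i)}\equiv-\sum_{j<m}\frac{z^m}{t(x_i)^{j+1}}\;t^j \pmod{t^m}.
$$
Hence $g|_{mx}$ extends to all of $\Omega$.

We may assume that $f$ is supported at one point $b$. Choose a scheme $Y$ of finite type, a smooth map $Y\to\cB$ of some relative dimension $d$, and a point $y_0\in Y$ over $b$. By \cite{DS} we may arrange that the universal bundle $P$ is trivialized on a Zariski neighbourhood of $x\times Y$. Let $Y'\subset Y\times\Omega$ be the open subscheme where $x_1$ and $x_2$ lie in that neighbourhood. Reglue $P$ along $x_1\cup x_2$ by means of $g$ to get a bundle $P'$ on $X\times Y'$. Over $D^*$ it inherits a level structure from $P$. This level structure extends to $Y'$, because $g|_{mx}$ does.

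Let $Z\to Y'$ be the scheme of isomorphisms $P'\simeq\Fr(P)$ in $\cB$, and $p:Z\to D$ the projection. Over $D^*$ our substitution is a change of coordinate. So $Y'|_{D^*}$ is open in the pullback to $Y$ of the support of the Hecke kernel. Therefore $Z|_{D^*}$ is smooth of relative dimension $d$ over the stack of shtukas with legs $x_1,x_2$, and the Satake sheaves match. The trace map gives
\begin{equation}
\label{eq_tracemap}
R^{2d}p_!\cS(d)|_{D^*}\to\cH^0_{V\boxtimes V^*}|_{D^*}.
\end{equation}

Let $Z_0\subset Z|_{D_0}$ be the closed subscheme $g=1$. It is open in $D_0\times(Y\times_\cB\cB^{\Fr})$, so it is smooth of relative dimension $d$ over $D_0$. It has a section given by $y_0$. The class of this section, followed by the unit $(\Qlb)_{Z_0}\to\cS|_{D_0}$, defines a section of $R^{2d}p_!\cS(d)$ over $D_0$. Its image under (\ref{eq_tracemap}) on $D_0^*$ is $\cre(f)$ up to a nonzero scalar. Since $D$ and $D_0$ are strictly henselian with the same closed point, the section extends from $D_0$ to $D$. Now apply (\ref{eq_tracemap}).
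\end{proof}

\medskip\noindent
3.2 \ Take a base point on $D_0^*$, and let $(\gamma_1,\gamma_2)\in\pi\times\pi$ come from $\pi_1(D^*)$. By Lemma~\ref{Lm_extend} it fixes $\cre(f)$ for all $f$. So for any $\delta\in\pi$ the excursion operators attached to the function $\tr(g_1g_2^{-1},V)$ at $(\delta\gamma_1,\gamma_2)$ and at $(\delta,1)$ coincide. Thus
$$
\tr(\sigma(\delta\gamma_1\gamma_2^{-1}),V)=\tr(\sigma(\delta),V)\qquad\hbox{for all }\delta\in\pi .
$$
As $V_\sigma|_\pi$ is semisimple and $V$ is faithful, $\sigma(\gamma_1)=\sigma(\gamma_2)$.

Let $\Theta\ne1$ be a finite continuous quotient of the image under $\sigma$ of the inertia group at $x$. It is the Galois group of an extension $k((\xi))$ of $k((t))$, of degree $e$ say. Write $t=\phi(\xi)$. For $\theta\in\Theta-\{1\}$ let $i(\theta)$ be the $\xi$-adic valuation of $\theta\xi-\xi$.

We have shown that the pullbacks of this $\Theta$-torsor by $x_1$ and $x_2$ are isomorphic over $D^*$, by an isomorphism which is the identity over $D_0^*$. Passing to normalizations, we get $\xi'\in k[[\xi,u]]$ with $\xi'\equiv\xi \bmod u$ and $\phi(\xi')=\phi(\xi)+u\phi(\xi)^m$. Write $\sim$ for equality up to a unit. By Weierstrass preparation,
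$$
\prod_{\theta\in\Theta}(\xi'-\theta\xi)\sim u\,\xi^{em}.
$$
Unique factorization and reduction modulo $u$ give $\xi'-\theta\xi\sim\xi^{i(\theta)}$ for $\theta\ne1$. Hence $\xi'-\xi\sim u\xi^c$ with $c=em-\sum i(\theta)$. Since $\xi'-\xi=(\xi'-\theta\xi)+(\theta\xi-\xi)$, we have $c\ge\max i(\theta)$. By Herbrand's formula (\cite{Se}, Ch.~IV, \S3), the last upper break of $\Theta$ is
$$
\frac1e\Bigl(\max i(\theta)+\sum i(\theta)\Bigr)-1\le m-1 .
$$
This proves Proposition~\ref{Pp_slopes}. \hfill$\square$

\bigskip\bigskip
\centerline{\scshape 4. Recognizing automorphic sheaves}

\bigskip\noindent
In this section we prove Proposition~\ref{Pp_criterion}. The difficulty is that the Hecke transforms of different terms of $F$ might cancel. We get around it with the identities $\wedge^rV=\Qlb$ and $\wedge^{r+1}V=0$.

\bigskip\noindent
4.1 \ Let $A$ be a pure irreducible perverse sheaf on $\cB_k$, and $C^m=\He_{V^{\boxtimes m}}(A)$. This complex is the sum of its shifted perverse cohomology sheaves. By averaging, the splitting can be made $\gS_m$-equivariant. Grouping the irreducible summands gives
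$$
C^m=\oplus_J\,C^m_J .
$$
Here $J$ runs through the sets of legs, and the constituents of $C^m_J$ are of product type in exactly the legs belonging to $J$. The group $\gS_m$ permutes these summands. Write $C^m_\all$ for the summand with $J$ the set of all legs. Its constituents have the form $B\boxtimes L_1\boxtimes\dots\boxtimes L_m[m]$. Denote by $|_\Delta$ the restriction to the main diagonal $\cB\times U$.

\begin{Lm}
\label{Lm_det}
If $(C^r_\all|_\Delta)^\sgn\ne0$, then $A$ is automorphic.
\end{Lm}
\begin{proof}
The complex $(C^r|_\Delta)^\sgn=\He_{\wedge^rV}(A)=A\boxtimes\Qlb$ is indecomposable. So it equals $(C^r_\all|_\Delta)^\sgn$. Apply $\He_V$ in a new leg, numbered $0$. We get
$$
\He_V(A)=\bigl(\He_V(C^r_\all)|_\Delta\bigr)^{\sgn},
$$
with the sign taken for $\gS_r$.

Put $J=\{1,\dots,r\}$. The complex $\He_V(C^r_\all)$ is an $\gS_r$-equivariant direct summand of $C^{r+1}$, and it is of product type in the legs of $J$. So its perverse cohomology lies in that of $C^{r+1}_J\oplus C^{r+1}_\all$, and the projection makes it an equivariant direct summand of this complex. Hence $\He_V(A)$ is a direct summand of
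$$
(C^{r+1}_J|_\Delta)^\sgn\oplus C^{r+1}_\all|_\Delta .
$$
By Frobenius reciprocity, the first term is the sign part for $\gS_{r+1}$ of $\oplus_{|J'|=r}C^{r+1}_{J'}|_\Delta$. It is therefore a summand of $\He_{\wedge^{r+1}V}(A)=0$. The second term is of product type. So $\He_V(A)$ is of product type.

Then $C^m$ is of product type in every leg, since any leg may be applied first. By fusion the same holds for $\He_{V^{\otimes m}}(A)$, and so for every $\He_R(A)$.
\end{proof}

\medskip\noindent
4.2 \ Product type can be read off from trace functions.

\begin{Lm}
\label{Lm_product}
Let $Z$ be a variety over $\Fq$, and $\cL$ a finite Frobenius-stable set of pure irreducible perverse sheaves on $Z_k$. Let $\cL_n$ be the span of the trace functions on $Z(\Fqn)$ of the members of $\cL$ fixed by $\Fr^n$. Let $\cG\in\K(\cB\times Z)$ satisfy $\tr_n\cG(b,\cdot)\in\cL_n$ for all $n$ and $b\in\cB(\Fqn)$. Then every constituent of $\cG$ has the form $B\boxtimes L$ with $L\in\cL$.
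\end{Lm}
\begin{proof}
The terms of $\cG$ of the required form satisfy the hypothesis. Remove them, and suppose that what remains is nonzero over a quasi-compact open of $\cB$. Restrict to this open. Let $C$ be one of the finitely many constituents, let $L\in\cL$, and let $p$ be the projection along $Z$. For any $B$ we have
$$
\Hom(p_!(C\otimes\DD L),B)=\Hom(C,B\boxtimes L).
$$
Taking for $B$ the shifts of irreducible perverse sheaves, we see that $p_!(C\otimes\DD L)$ lies in perverse degrees $<0$. Give each $C$ and each $L$ a Weil structure of weight $0$ over its field of definition. Then the perverse cohomology sheaves of $p_!(C\otimes\DD L)$ have weights $\le-1$.

Adding level structure, pull back to a scheme $Y$ that covers our open smoothly with connected fibres. Shift and twist so as to preserve perversity and weights. We use the orthogonality relations (\cite{Ka}, Sect.~1.7, 1.8). The trace functions of distinct geometrically irreducible perverse sheaves of weight $0$ are orthonormal up to $O(q^{-n/2})$, and $\tr_n\DD L$ is the complex conjugate of $\tr_nL$. So $\tr_np_!(C\otimes\DD L)$ has norm $O(q^{-n/2})$. Consequently the orthogonal projection of $\tr_nC$ to $\on{Funct}(Y(\Fqn))\otimes\cL_n$ tends to zero. For large $n$ the functions $\tr_nC$, with $C$ fixed by $\Fr^n$, are therefore linearly independent modulo this subspace.

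So the coefficient of $\tr_nC$ in $\tr_n\cG$ vanishes for large $n$. Suppose $C$ has period $e$ under Frobenius. For $n=je$ this coefficient is $\sum n_\alpha\alpha^j$, where the distinct nonzero numbers $\alpha$ label the terms of $\cG$ containing $C$, and $n_\alpha\ne0$ are their multiplicities. Such a sum does not vanish for all large $j$, a contradiction.
\end{proof}

\medskip\noindent
4.3 \ \emph{Proof of Proposition~\ref{Pp_criterion}.} Let $\cL$ be the set of irreducible summands of the perverse sheaves $\sym_*(L_1\boxtimes\dots\boxtimes L_r)[r]$ on $U^{(r)}$, with $L_i\in\cW$. If $\sigma\in\Sigma_n$ is of type $\cW$, then $\tr_n(\Lambda V_\sigma)\in\cL_n$. Let $(\lambda_D)$ be a linear functional on the functions on $U^{(r)}(\Fqn)$ that vanishes on $\cL_n$. By (\ref{eq_values}), the operator $\sum\lambda_DT_D$ vanishes at the parameters of type $\cW$. So it kills $\tr_nF$. This says that Lemma~\ref{Lm_product} applies to $\cG=\Lambda(F)$.

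Write $F=\sum n_A[A]$, with $A$ simple Weil perverse sheaves. Let $\Lambda(A)_\cL$ be the part of $\oplus_i\pH^i\Lambda(A)[-i]$ with constituents $B\boxtimes L$, $L\in\cL$. By Lemma~\ref{Lm_product}, $\Lambda(F)=\sum n_A[\Lambda(A)_\cL]$. Restricting to the main diagonal gives
\begin{equation}
\label{eq_diag}
F\boxtimes\Qlb=\sum n_A\,[\Lambda(A)_\cL|_\Delta].
\end{equation}
Over $k$, the complex $\Lambda(A)_\cL|_\Delta$ is a direct summand of $\Lambda(A)|_\Delta=A\boxtimes\Qlb$. By (\ref{eq_diag}), it is enough to show that it vanishes unless the constituents of $A$ are automorphic. Frobenius permutes these constituents transitively, so we may replace $A$ by one of them.

Let $C$ be a constituent of $C^r$ such that $\sym_*C$ contains $B\boxtimes L$ with $L\in\cL$. Off the diagonals $\sym$ is \'etale and $L$ is nonzero. So there $C$ agrees with a sheaf $B\boxtimes L_1\boxtimes\dots\boxtimes L_r[r]$. Both are irreducible, so they agree everywhere. Hence $\Lambda(A)_\cL$ is isomorphic to a summand of $(\sym_*C^r_\all)^\sgn$, and Lemma~\ref{Lm_det} finishes the proof. \hfill$\square$

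\bigskip\bigskip
\centerline{\scshape 5. Averaging functors}

\bigskip\noindent
5.1 \ We prove Proposition~\ref{Pp_averaging}. The plan is to count poles of $L$-functions by Hankel determinants. For non-tempered $\sigma$, the poles of $L(V_\sigma^*\otimes V_\sigma,t)$ may be cancelled by zeros. So we first change the test local system in order to move the zeros away.

For geometrically semisimple local systems $W,E$ put
$$
h^i(W,E)=H^i_c(U'_k,W^*\otimes E)(1).
$$
Then $h^0=0$ and $h^2(W,E)=\Hom_\pi(W,E)$. Consider the semisimple category of direct sums of members of $\cW$. Let $W$ be a mixed Weil local system in this category. The functor $h^1(W,\cdot)$ on it is corepresented by an object $\tau W$, which inherits a Weil structure:
$$
\Hom_\pi(\tau W,E)=h^1(W,E).
$$
Take $E$ pure of weight $0$ here. By \cite{De}, if $W$ has weights $\ge w$, then $\tau W$ is mixed with weights $\ge w+1$.

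For each Frobenius orbit $O\subset\cW$, give $W_O=\oplus_{L\in O}L$ a Weil structure of weight $0$. For an integer $M$ put $W_{O,M}=\oplus_{j=0}^M\tau^jW_O$.

Let $\sigma'\in\Sigma_n$ and $E=V_{\sigma'}$. Let $E''\subset E$ be the sum of the geometric summands that are not in $\cW$. The classes $h^2-h^1$ of the pairs $(\tau^jW_O,E)$ telescope. So in the Grothendieck group of $\Fr^n$-modules
$$
h^2(W_{O,M},E)-h^1(W_{O,M},E)=P-Q,
$$
where
$$
P=\Hom_\pi(W_O,E),\qquad Q=\Hom_\pi(\tau^{M+1}W_O,E)\oplus h^1(W_{O,M},E'').
$$
Let $c_d\in\TT_n$ be the operator of $\Av^d_W$ for $W=W_{O,M}^*(1)$. By (\ref{eq_values}),
\begin{equation}
\label{eq_L}
\sum_d c_d(\sigma')t^d=\frac{\det(1-t\Fr^n,Q)}{\det(1-t\Fr^n,P)}.
\end{equation}

First take $n=1$ and $\sigma'=\sigma$. Then $E''=0$, and the absolute values of the eigenvalues of Frobenius on $Q$ tend to zero as $M\to\infty$. Fix $M$ so large that the fraction (\ref{eq_L}) is reduced for $\sigma$. Let $a=a_O$ be the dimension of $P$ for $\sigma$.

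By Proposition~\ref{Pp_slopes} and the Grothendieck--Ogg--Shafarevich formula, $\dim Q$ is bounded independently of $n$ and $\sigma'$. Choose $d$ greater than this bound, and put
$$
\Pi_O=\det\bigl(\Av_W^{d+i+j}\bigr)_{0\le i,j<a},
$$
with the factors of each monomial composed in any order. Its value at $\sigma'$ is the Hankel determinant $\det(c_{d+i+j}(\sigma'))$.

The sequence $(c_i(\sigma'))_{i\ge d}$ satisfies the linear recurrence given by the denominator of (\ref{eq_L}). If $\dim P<a$, the determinant therefore vanishes. For $\sigma'=\sigma$ it does not. Indeed, a relation among its rows would propagate, by the recurrence of order $a$, to a recurrence of order $<a$ for all large indices. This is impossible for a reduced fraction whose denominator has degree $a$.

Let $\Pi$ be the product of the $\Pi_O$. Then $\Pi_1(\sigma)\ne0$. If $\Pi_n(\sigma')\ne0$, then $V_{\sigma'}|_\pi$ has at least $a_O$ irreducible summands in each orbit $O$. These already account for the whole rank $r$. So $\sigma'$ is of type $\cW$. \hfill$\square$

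\bigskip\noindent
5.2 \ \emph{Proof of Theorem~\ref{Th1}.} An element $T\in\TT_n$ that vanishes on $\Sigma_n$ is zero. Indeed, it is nilpotent by (L2). Its adjoint for the Petersson product lies in $\TT_n$, so $T$ is also normal.

Let $\Pi$ and $\cW$ be as in Proposition~\ref{Pp_averaging}. For $b:\Spec\Fq\to\cB$ put $F=\Pi(b_!\Qlb)\in\K(\cB)$. If $T\in\TT_n$ vanishes at the parameters of type $\cW$, then $T\Pi_n=0$. So $F$ satisfies the hypothesis of Proposition~\ref{Pp_criterion}, and its constituents are automorphic. A simple Weil sheaf that is reducible over $k$ has trace zero over $\Fq$. Hence $\tr F$ is a locally finite combination of traces of Weil automorphic sheaves. The functions $\tr(b_!\Qlb)$ span $C_c$. So the first assertion of the theorem holds for all $f\in\Pi_1C_c$.

As $\sigma$ varies, the operators $\Pi_1$ have no common zero on $\Sigma_1$. Every character of $\TT$ extends to $\gE$. So finitely many of these operators generate the unit ideal of $\TT$, and the spaces $\Pi_1C_c$ add up to $C_c$.

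Finally, the functions $\tr A$ take values in $\Qb$. If $f$ does too, apply a $\Qb$-linear projection $\Qlb\to\Qb$ to the coefficients $c_A$. \hfill$\square$

\begin{Cor}
\label{Cor_finite}
The restrictions $\sigma|_\pi$ with $\sigma\in\Sigma_1$ form finitely many conjugacy classes.
\end{Cor}
\begin{proof}
By the proof above, there are finitely many possibilities for $V_\sigma|_\pi$. A semisimple homomorphism to $\GL(V)$ comes from finitely many conjugacy classes of homomorphisms to $\Gc$, by \cite{Vi}.
\end{proof}

\bigskip
\centerline{\scshape 6. Excursion operators and rationality}

\bigskip\noindent
6.1 \ Let $\cO$ be the ring of functions on the scheme $\Hom(\pi,\Gc)$. Call the $\Gc$-equivariant modules $R\otimes\cO$, for $R\in\Rep(\Gc)$, \emph{free}. Let $\gA_R$ be the algebra of equivariant endomorphisms of $R\otimes\cO$. It receives a tautological homomorphism from $\pi$. Every morphism of free modules is a composite
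$$
R_1\otimes\cO\to R\otimes\cO\stackrel{\gamma}{\to}R\otimes\cO\to R_2\otimes\cO,
$$
where $R\in\Rep(\Gc^I)$, $\gamma\in\pi^I$, and the outer maps come from $\Rep(\Gc)$.

Suppose $h$ is a linear functor from $\Rep(\Gc)$ to a $\Qlb$-linear additive category. Suppose that $\pi^I$ acts on $h(R|_{\Gc})$ for all $R\in\Rep(\Gc^I)$, naturally in $R$ and compatibly with fusion. Then applying $h$ to the composites above extends $h$ to a functor on free modules. This is the construction of excursion operators in the form given in \cite{LZ}. It is written there for vector spaces, and the general case follows by Yoneda's lemma. By (L1) it applies to each leg of the fibres of $\cH^0$.

It also applies to $h(R)=\He_{R,y}(A)$, where $A$ is a direct sum of automorphic sheaves. Indeed, for $R\in\Rep(\Gc^I)$ the complex $\He_R(A)$ is a sum of shifts of sheaves $B\boxtimes L$, with $L$ an exterior product of local systems. So paths in $U^I$ act on its restrictions to the fibres $\cB$. A morphism $B\boxtimes L\to B'\boxtimes L'[i]$ lies in
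$$
\oplus_j\;\on{Ext}^{i-j}(B,B')\otimes H^j(U_k^I,L^*\otimes L'),
$$
and only the term $j=0$ survives on a fibre. Hence this parallel transport is independent of the decomposition and commutes with all morphisms.

Fix $w\in\Gamma$ lifting the geometric Frobenius. Conjugation by $w$ on $\pi$ induces automorphisms of $\cO$ and of $\gA_R$, which we denote by $\theta$. For $a\in\gA_R$ let $\Ex(R,a)\in\gE$ be the excursion operator of the function
$$
\sigma\mapsto\tr\bigl(a(\sigma|_\pi)\,\sigma(w),R\bigr).
$$
Explicitly, $\Ex(R,a)=\ann\circ(a,w^{-1})\circ\cre$. Here $\cre$ and $\ann$ come from the unit and the counit of $R\otimes R^*$. These operators span $\gE$, because $\Hom(\Gamma,\Gc)$ is closed in $\Hom(\pi,\Gc)\times\Gc$ and $\cO(\Gc)=\oplus_R\End(R)$.

\bigskip\noindent
6.2 \ Let $A$ be a Weil perverse sheaf which over $k$ is a direct sum of automorphic sheaves. For $b\in\cB(\Fq)$, the cohomology sheaves of $\He_R(A)|_{b\times U}$ are Weil local systems. Let $M^i_{A,b}$ be their fibres at $y$. Both $\Gamma$ and $\gA_R$ act on these fibres. The two actions agree on $\pi$, and $waw^{-1}=\theta(a)$.

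\begin{Pp}
\label{Pp_trace}
For $f\in C_c$ and $a\in\gA_R$ we have
$$
\<\Ex(R,a)f,\,\tr A\>=\sum_b\frac{f(b)}{|\Aut b|}\sum_i(-1)^i\tr(aw,M^i_{A,b}).
$$
\end{Pp}
\begin{proof}
We use the calculus of kernels, as in the unramified case treated in \cite{A2}. In this proof sheaves may be ind-constructible, so that all direct images with compact supports exist.

A kernel $\cK$ on $\cB\times\cB$ defines the functor $\Phi(K)=p_{2!}(p_1^*K\otimes\cK)$. Let $\Tr(\Phi)$ be the cohomology with compact supports of the restriction of $\cK$ to the diagonal. Base change gives an isomorphism
$$
\rot:\Tr(\Phi_1\Phi_2)\simeq\Tr(\Phi_2\Phi_1).
$$
It also identifies $\Tr(\Fr^*)$ with $C_c$. More generally, it identifies the trace of $\Fr^*$ composed with a Hecke functor with the cohomology of shtukas. We orient the Hecke functors so that $\He_R$ corresponds to $\cH_R$.

A constructible $K$ defines a functor from the point to $\cB$. Its left adjoint is given by the kernel $\DD K$, with unit $\Delta_!\Qlb\to\DD K\boxtimes K$. So a map $v:\Phi(K)\to K$ defines a functional $[\,\cdot\,,v]$, namely
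\begin{equation}
\label{eq_pairing}
\Tr(\Phi)\to\RG_c(\cB,\Phi(K)\otimes\DD K)\stackrel{v}{\to}\RG_c(\cB,K\otimes\DD K)\to\Qlb .
\end{equation}
It is natural in the kernel $\Phi$, and it has three further properties.

(a) If $\Phi=\Fr^*$, then (\ref{eq_pairing}) is given by the Lefschetz--Verdier local terms of $v$. For the Frobenius correspondence these are the traces on stalks (\cite{Va} for schemes, \cite{GV} for stacks). So $[f,v]=\sum_bf(b)\tr(v,K_b)/|\Aut b|$.

(b) Let $K=A$, and let $\Phi$ be $\Fr^*$ composed with a Hecke functor. As the legs vary, the first arrow of (\ref{eq_pairing}) is a morphism of complexes on $U^I$. Both sides have ind-lisse cohomology, by (L1) and Section~6.1. So this arrow commutes with parallel transport, and hence with $\gA_R$ acting in a leg.

(c) Put $H=\He_{R,y}$ and $H'=\He_{R^*,y}$. Then $H'$ is left adjoint to $H$ as a kernel, with unit $\cre$ and counit $\ann$. Let $u:\Fr^*H(A)\to H(A)$ have the transpose $u':H'\Fr^*H(A)\to A$. Since the adjunction for $H(A)$ is the composite of those for $H$ and for $A$,
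$$
[f,u]=[\rot(\cre f),u'],\qquad \rot:\Tr(\Fr^*HH')\simeq\Tr(H'\Fr^*H).
$$
We have $H'\Fr^*\simeq\Fr^*\He_{R^*,\Fr y}$. So $\rot$ goes from the cohomology of shtukas with legs $(y,y)$ to the one with legs $(y,\Fr y)$. It is induced by moving the first modification of an iterated shtuka to the end. Thus it is, by definition, the inverse of the partial Frobenius map in the leg carrying $R^*$.

Let $\gamma$ be the path from $y$ to $\Fr y$ such that $w$ acts on Weil local systems as $\gamma$ followed by the Weil structure. Let $\gamma_1$ and $\gamma_2$ denote transport along $\gamma$ in the legs of $R$ and $R^*$. Let $v$ be the Weil structure of $A$. Take for $u$ the composite
$$
\Fr^*\He_{R,y}(A)\stackrel{\gamma a}{\longrightarrow}\Fr^*\He_{R,\Fr y}(A)\simeq\He_{R,y}(\Fr^*A)\stackrel{v}{\to}\He_{R,y}(A).
$$
It acts on $M^i_{A,b}$ as $wa$. By (a), $[f,u]$ is the right-hand side of the proposition. Its transpose is $u'=v\circ\Fr^*(\ann\circ\gamma_1a)$. So by (c) and (b),
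$$
[f,u]=[\ann\,\gamma_1a\rot(\cre f),\,v].
$$
Since $\ann$ is horizontal along the diagonal, $\ann\circ\gamma_1=\ann\circ\gamma_2^{-1}$. Also $\gamma_2^{-1}\rot$ is the action of $w^{-1}$ in the leg of $R^*$. Hence $[f,u]=[\Ex(R,a)f,v]$, which by (a) is the left-hand side.
\end{proof}

Taking $R$ trivial in the first assertion below, we get the following.

\begin{Cor}
\label{Cor_eigen}
1) If $A$ is a Weil automorphic sheaf, then $\<\cdot,\tr A\>$ is an eigenfunctional for the geometric excursion operators. The eigenvalue is the character by which $\cO^{\Gc}$ acts on $A$.

\noindent
2) If $F$ is a Weil Hecke eigensheaf with eigenvalue $\sigma$, and is a direct sum of automorphic sheaves over $k$, then $\<\cdot,\tr F\>$ is an eigenfunctional for $\gE$ with eigenvalue $\sigma$. \hfill$\square$
\end{Cor}

\medskip\noindent
6.3 \ \emph{Proof of Theorem~\ref{Th3}.} Fix $R$. Let $m$ be the degree of the closed point under $y$. The Frobenius element at $y$ is $\gamma_0w^m$ for some $\gamma_0\in\pi$. Call a finite-dimensional module $M$ over $\gA_R\rtimes_\theta w^\ZZ$ \emph{algebraic} if $\gamma_0w^m$ has algebraic eigenvalues on it. If $A$ is a Weil automorphic sheaf, then $M^i_{A,b}$ is algebraic, because $\He_R(A)$ is pure. Put $\lambda_M(a)=\tr(aw,M)$.

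\begin{Lm}
\label{Lm_linear}
The functionals $\lambda_M$ on $\gA_R$, with $M$ algebraic, lie in the $\Qb$-span of a family that is linearly independent over $\Qlb$.
\end{Lm}
\begin{proof}
We may assume that $M$ is simple. Then $M$ is semisimple over $\gA_R$, and $w$ permutes its isotypic components transitively. If there are several, $\lambda_M=0$. If there is one, then $M=M_0\otimes M_1$ with $M_0$ simple over $\gA_R$, and $w=w_0\otimes w_1$. Simplicity forces $\dim M_1=1$. So we may assume that $M$ is simple over $\gA_R$.

Two such modules that are isomorphic over $\gA_R$ differ by multiplying $w$ by a scalar $c$. Comparing the eigenvalues of $\gamma_0w^m$ shows that $c\in\Qb$. So their functionals are proportional over $\Qb$. Choose one algebraic $M$ for each isomorphism class over $\gA_R$ that occurs. The corresponding functionals are linearly independent by the Jacobson density theorem.
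\end{proof}

Let $f_1,\dots,f_s$ be a basis of $C_\cusp$ consisting of $\QQ$-valued forms. The pairing is nondegenerate on $C_\cusp$. So the numbers $\<Tf_i,f_j\>$ are rational coordinates of $T\in\End(C_\cusp)$.

By Theorem~\ref{Th1}, write $f_j=\sum c_A\tr A$ with $c_A\in\Qb$. For a given $b$, only finitely many of these $A$ have a nonzero $M^*_{A,b}$. So by Proposition~\ref{Pp_trace}, each functional
$$
a\mapsto\<\Ex(R,a)f_i,f_j\>
$$
is a finite $\Qb$-linear combination of functionals $\lambda_M$ with $M$ algebraic. By Lemma~\ref{Lm_linear}, the space of linear relations among these $s^2$ functionals is defined over $\Qb$. Its annihilator is the subspace $\Ex(R,\gA_R)\subset\End(C_\cusp)$, which is therefore defined over $\Qb$.

The sum of these subspaces over all $R$ is the image of $\gE$. So this commutative algebra is defined over $\Qb$, and so are its generalized eigenspaces. \hfill$\square$

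\bigskip\noindent
6.4 \ \emph{Proof of Theorem~\ref{Th4}.} 1) Take a second prime $\ell'\nmid q$, possibly equal to $\ell$, and an embedding $\Qb\subset\bar\QQ_{\ell'}$. By \cite{LL,Dr2}, extended to perverse sheaves on stacks in \cite{Zh}, a geometrically irreducible pure Weil perverse sheaf $B$ has an $\ell'$-adic companion $B'$. This is a sheaf of the same kind with the same trace functions over all $\Fqn$.

Let $A$ be a Weil automorphic sheaf. Over a quasi-compact open of $\cB$ and a finite extension of $\Fq$, the class of $\He_R(A)$ is a combination of classes $[B\boxtimes L]$. The Hecke operators on trace functions do not depend on $\ell$, and trace functions determine classes. So $[\He_R(A')]$ is the same combination of the classes $[B'\boxtimes L']$, where $L'$ is again a local system. No constituent cancels in the class of a pure complex, since its perverse cohomology sheaves have distinct weights. Hence $A'$ is automorphic.

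2) Consider the algebra of endomorphisms of $C_\cusp(\Qb)$ that commute with the Hecke algebra of level $N$ and preserve the line through each functional $\<\cdot,\tr A\>$. These functionals span the dual space by Theorem~\ref{Th1}. So the algebra is commutative and semisimple. By 1) it is independent of $\ell$ and stable under $\on{Gal}(\Qb/\QQ)$. It is defined by linear conditions. So by Corollary~\ref{Cor_eigen} its extension to $\Qlb$ contains the geometric excursion operators. Let the $C_\alpha$ be the common eigenspaces of this algebra and the spherical Hecke operators.

Suppose that $C_\alpha\otimes\Qlb$ projects nontrivially to $\gH_\sigma$ and to $\gH_{\sigma'}$. We may assume $\sigma|_\pi=\sigma'|_\pi$. By Chebotarev's theorem, $\sigma'=g\sigma g^{-1}$ for some $g\in\GL(V)$, and $g$ commutes with $\sigma(\pi)$. If $\sigma(\pi)$ is Zariski dense in $\sigma(\Gamma)$, it follows that $\sigma'=\sigma$. \hfill$\square$

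\bigskip\bigskip
\centerline{\scshape 7. Hecke eigensheaves}

\bigskip\noindent
7.1 \ In this section $G$ is semisimple. Let $E:\pi\to\Gc$ be the restriction of a geometrically irreducible parameter, and $S$ its centralizer. The group $S$ is finite, and the extensions $\sigma$ of $E$ to $\Gamma$ form a torsor under it.

\begin{Pp}
\label{Pp_eigensheaf}
Let $A$ be a Weil automorphic sheaf on which $\cO^{\Gc}$ acts by evaluation at $E$. For each extension $\sigma$ of $E$ there is a perverse Weil Hecke eigensheaf $F_\sigma$ with eigenvalue $\sigma$, a direct sum of automorphic sheaves over $k$, such that
$$
\tr A=\frac{1}{|S|}\sum_\sigma\tr F_\sigma .
$$
\end{Pp}
\begin{proof}
Let $\gm\subset\cO^{\Gc}$ be the ideal of $E$, and $\cO_E=\cO/\gm\cO$. The ideal $\gm$ kills $A$, and hence every $\He_{R,y}(A)$. So the functor of Section~6.1 factors through the modules $R\otimes\cO_E$. Since $E$ is irreducible, all points of $\Spec\cO_E$ lie on its closed orbit $\Gc/S$. So the ideal $\gn\subset\cO_E$ of this orbit consists of nilpotent elements.

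\smallskip\noindent
\emph{Step 1. Each $\He_{R,y}(A)$ is perverse.} Choose $R_0$ containing all irreducible representations of $S$. Any $R\otimes\cO_E$ is a direct summand of a sum of copies of $R_0\otimes\cO_E$. Indeed, this holds modulo $\gn$, equivariant maps lift, and an endomorphism congruent to $1$ modulo $\gn$ is invertible. So there is a largest integer $c\ge0$ such that $\pH^c\He_{R,y}(A)\ne0$ for some $R$.

We use a doubling argument, in the spirit of \cite{Ga1}. By hard Lefschetz there is an irreducible $B$ such that $B[c]$ and $B[-c]$ are both summands of $\He_{R,y}(A)$. By adjunction, the first gives a nonzero map $\He_{R^*,y}(B)\to A[-c]$. So $\He_{R^*,y}(B)$ has perverse cohomology in a degree $\ge c$. The second then shows that $\He_{R^*\otimes R,y}(A)$ has perverse cohomology in a degree $\ge2c$. Hence $c=0$. Negative degrees are excluded by hard Lefschetz.

\smallskip\noindent
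\emph{Step 2. The geometric eigensheaf.} Consider the semisimple category of perverse sheaves that are sums of constituents of the $\He_{R,y}(A)$. These constituents are automorphic, since Hecke functors commute. By Step~1, the functors $\He_{R,y}$ preserve this category. Free modules are projective. So, taking cokernels, we extend $R\otimes\cO_E\mapsto\He_{R,y}(A)$ to a right exact functor $M\mapsto M\star A$ on finitely generated equivariant $\cO_E$-modules. For $R\in\Rep(\Gc^I)$ we have
$$
\He_{R,y}(M\star A)=(R\otimes M)\star A ,
$$
and the monodromy of $\pi^I$ on the left is the tautological action on the right. For free $M$ this is the definition, and the general case follows by passing to quotients.

We claim that $(\cO_E/\gn)\star A=A$. Otherwise, as $A$ is irreducible, some map $\nu:R\otimes\cO_E\to\gn$ induces a surjection $\He_{R,y}(A)\to A$. Then all tensor powers of $\nu$ induce surjections onto $A$. But the high powers of $\nu$ vanish, a contradiction.

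Regard $\cO(\Gc)$ as an $\cO_E$-module through the orbit map $g\mapsto gEg^{-1}$, and put $F=\cO(\Gc)\star A$. The group $S$ acts on $F$ through right translations, and $F^S=A$ by the claim. View $R\otimes\cO(\Gc)$ as the space of maps $\varphi:\Gc\to R$. The substitution $\varphi(g)\mapsto g^{-1}\varphi(g)$ gives $\pi^I$-equivariant isomorphisms
$$
\He_{R,y}(F)\simeq F\otimes R_E ,
$$
compatible with fusion and composition. Now $\He_R(F)$ is a sum of sheaves $B\boxtimes L$, with $B$ perverse and $L$ a local system. Morphisms between such sums are the same as $\pi^I$-equivariant morphisms between their fibres at $y$. So $F$ is a Hecke eigensheaf with eigenvalue $E$.

\smallskip\noindent
\emph{Step 3. Weil structures.} As in Section~6.2, the element $w$ and the Weil structure of $A$ give isomorphisms $\Fr^*\He_{R,y}(A)\simeq\He_{R,y}(A)$. They intertwine each morphism of free modules with its image under $\theta$. So a $\theta$-semilinear automorphism of $M$ defines a Weil structure on $M\star A$.

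Given $\sigma$, right translation by $\sigma(w)$ is such an automorphism of $\cO(\Gc)$. Let $F_\sigma$ be $F$ with the resulting Weil structure. The substitution of Step~2 turns this translation into its product with the action of $\sigma(w)$ on $R$. So $F_\sigma$ is a Weil eigensheaf with eigenvalue $\sigma$. As $\sigma$ varies, these Weil structures form an $S$-orbit, and each induces the given one on $F^S=A$. Averaging the traces gives the formula.
\end{proof}

\medskip\noindent
7.2 \ \emph{Proof of Theorem~\ref{Th2}.} By Corollary~\ref{Cor_finite}, some element of $\cO^{\Gc}$ equals $1$ at the geometrically irreducible members of $\Sigma_1$ and $0$ at the others. A suitable polynomial in it gives an idempotent $e\in\gE$ with the same values. The algebra $e\gE$ has finitely many characters. So $eC_c$ is finite-dimensional.

Let $f\in\gH_\sigma$ be nonzero. It is a Hecke eigenform. Transposition for $\<\,,\>$ exchanges the Hecke operators of $R$ and $R^*$. So $\<\cdot,f\>$ factors through the quotient of $C_c$ by a maximal ideal of $\TT$. This quotient is a finite-dimensional $\gE$-module. By Chebotarev's theorem, each parameter occurring in it has the same adjoint local system as $\sigma$. A parameter is geometrically irreducible exactly when its adjoint local system has no $\pi$-invariants. So $e$ acts on the quotient as the identity, and $\<g,f\>=\<eg,f\>$ for all $g\in C_c$.

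Write $f=\sum c_A\tr A$ as in Theorem~\ref{Th1}. By Corollary~\ref{Cor_eigen}, we may keep only the nonzero terms on which $e$ has eigenvalue $1$. They lie in the dual of $eC_c$. So $f$ is a combination of finitely many of them.

For such an $A$ let $\gm\subset\cO^{\Gc}$ be the kernel of its character. Then $\gm C_c\ne C_c$, so this character extends to $\gE$. Hence it is the evaluation at the restriction of a geometrically irreducible parameter. Proposition~\ref{Pp_eigensheaf} now gives the first assertion.

By Theorem~\ref{Th1}, the functionals $\<\cdot,\tr A\>$ span the dual of $\gH_\sigma$. If one of them is nonzero on $\gH_\sigma$, then Proposition~\ref{Pp_eigensheaf} applies to it with $E=\sigma|_\pi$. By Corollary~\ref{Cor_eigen}, the functional $\<\cdot,\tr F_{\sigma'}\>$ vanishes on $\gH_\sigma$ unless $\sigma'$ is conjugate to $\sigma$. This gives the second assertion. \hfill$\square$

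\end{document}
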